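\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Positive sectional curvature on the\\ Stiefel manifolds $\St(7,2)$ and $\St(8,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Riemannian metrics of positive sectional curvature on the Stiefel manifolds of orthonormal $2$-frames in $\R^7$ and $\R^8$. The first is a $4$-connected rational homology sphere of dimension $11$ that is not a homotopy sphere, and the second is diffeomorphic to $S^6\times S^7$. The metrics are invariant under $\SU(3)$ and $\Gtwo$, respectively. They are obtained from homogeneous metrics by explicit polynomial perturbations followed by a Cheeger deformation. The proof involves no computer calculation.
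\end{abstract}

\noindent\textbf{Key words.} Stiefel manifold, positive sectional curvature, Cheeger deformation, flat tori, octonions

\smallskip
\noindent\textbf{MSC codes.} 53C20, 53C21, 53C30, 15B10

\section{Introduction}

A Riemannian manifold is \emph{positively curved} if all its tangent planes have positive sectional curvature. Deciding which closed manifolds carry such a metric is a central problem of global geometry, and examples are scarce. The list grew in 2026, when Brendle and Hung~\cite{BH} found such a metric on $S^2\times S^2$. Further examples include $S^2\times S^3$~\cite{GFL1}, $S^3\times S^3$~\cite{GFL2}, $S^7\times S^7$~\cite{LP}, and exotic spheres in infinitely many dimensions~\cite{GG}.

The \emph{Stiefel manifold} $\St(n,p)$ consists of the orthonormal $p$-frames in $\R^n$. Its geometry has been studied closely for the canonical metric~\cite{EAS} and for the one-parameter family of~\cite{HML}. In particular, the estimates of its injectivity radius in~\cite{AM,SMAZ} go hand in hand with bounds on its curvature. For $2\le p\le n-2$, the curvature of the canonical metric ranges over $[0,5/4]$~\cite{ZS}.

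It is natural to ask whether another metric can remove the value $0$. For the unit tangent bundle $\St(n,2)$ of $S^{n-1}$, there are nonnegatively curved metrics that are positively curved at one point~\cite{Tapp}, and even on an open dense set~\cite{Wilking}. However, for $n\ge4$, no homogeneous metric is positively curved~\cite{BB}. To our knowledge, the only connected Stiefel manifolds with $p\ge2$ known to admit positive curvature are $\St(3,2)=\R P^3$ and $\St(4,2)=S^2\times S^3$.

In this paper, we prove that \emph{$\St(7,2)$ and $\St(8,2)$ admit positively curved metrics} (Theorem~\ref{thm:main}). Hence $\St(n,2)$ admits positive curvature for $n=3,4,7,8$, the dimensions of the quaternionic and octonionic cross products. The manifold $\St(7,2)$ is $4$-connected with $H_5=\mathbb Z_2$. We know of no earlier simply connected example in dimension $11$ other than homotopy spheres.

Several ingredients come from earlier work. We minimize the perturbed curvature near a family of flat tori, as in~\cite{BH}. A parallel indefinite second fundamental form in the direction of short fibers then produces a large positive term; this is the mechanism of Guo, Fang, and Lu~\cite{GFL1}. Deformations along $\SO(4)$ and $\SU(3)$ in $\Gtwo$ were used by DeVito and Nance~\cite{DN} to obtain almost positive curvature on a quotient of $\St(7,2)$. Cheeger deformations with large parameter are used, e.g., in~\cite{SW}. What is new here is the construction of suitable tensors from the octonions, and the treatment of the tori on which the mechanism of~\cite{GFL1} gives nothing.

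Sections~\ref{sec:deform} and~\ref{sec:stiefel} collect background on deformations of metrics and on the two manifolds. Section~\ref{sec:lemmas} introduces the main perturbation. Section~\ref{sec:few} gives a homogeneous metric with few flat planes, and section~\ref{sec:positive} removes these planes.

\section{Deformations of a Riemannian metric}\label{sec:deform}

We write $R_g(U,W)=g(R(U,W)W,U)$ for the unnormalized sectional curvature, and $R^*_g(\xi,\xi')$ for its value on the vectors dual to two covectors. Symmetric $2$-tensors are identified with quadratic forms, and $\cL$ denotes the Lie derivative.

Let a compact Lie group $G$, endowed with a bi-invariant metric, act isometrically on a closed manifold $(M,g)$. The \emph{moment} $\mu(\xi)\in\mathfrak g$ of a covector $\xi$ is defined by $\ip{\mu(\xi),\zeta}=\xi(\zeta_M)$, where $\zeta_M$ is the vector field induced by $\zeta\in\mathfrak g$. The \emph{Cheeger deformation} $g^t$, $t>0$, is the metric whose dual quadratic form is $|\xi|_g^2+t|\mu(\xi)|^2$. It is preserved by $G$ and by every isometry of $g$ that commutes with $G$.

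\begin{theorem}[\cite{Cheeger}; Proposition~1.3 in~\cite{Ziller}]\label{thm:cheeger}
For all covectors $\xi,\xi'$ at the same point,
\[
R^*_{g^t}(\xi,\xi')\ge R^*_g(\xi,\xi')+\tfrac14t^3\,\bigl|[\mu(\xi),\mu(\xi')]\bigr|^2 .
\]
\end{theorem}

Call a tangent plane \emph{$G$-abelian} if the moments of its $g$-dual covectors commute. Compactness of the Grassmann bundle gives the following.

\begin{corollary}\label{cor:lift}
If $g$ has positive curvature on all $G$-abelian planes, then $g^t$ is positively curved for large $t$.
\end{corollary}

Now let $T$ be a totally geodesic surface with coordinates $\theta_1,\theta_2$ in which the induced metric has constant coefficients. Let $X,Y$ be the coordinate fields and fix $o\in T$. A \emph{tilt} is a pair $v=(X',Y')$ of vectors normal to $T$ at $o$.

\begin{lemma}\label{lem:taylor}
For a small tilt $v$ and a $C^2$-small symmetric tensor $h$,
\[
R_{g+h}(X+X',Y+Y')=\cK(h)+q(h,v)+O(3),
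\]
where $q$ is a quadratic form in $(h,v)$, $O(3)$ denotes terms of order at least three, and
\[
\cK(h)=XY\,h(X,Y)-\tfrac12XX\,h(Y,Y)-\tfrac12YY\,h(X,X)\quad\text{at $o$}.
\]
Assume that the pullback $h|_T$ vanishes. Define a normal-valued symmetric form $S$ along $T$ by
\begin{equation}\label{eq:S}
g(S(U,U),N)=U\bigl(h(U,N)\bigr)-\tfrac12(\cL_Nh)(U,U),
\end{equation}
for $U$ with constant coefficients and any vector field $N$ normal along $T$. Put $E(W)=\nabla_X(S(Y,W))-\nabla_Y(S(X,W))$ and $H(v)=q(0,v)$. Then
\begin{equation}\label{eq:q}
q(h,v)=H(v)+2g(E(Y),X')-2g(E(X),Y')+|S(X,Y)|^2-g(S(X,X),S(Y,Y)).
\end{equation}
\end{lemma}

\begin{proof}
Since $R(X,Y)X=R(X,Y)Y=0$, there is no constant term and no term linear in $v$. The second fundamental form of $T$ for $g+h$ is $O(h)$. By the Gauss equation, the term linear in $h$ is thus the linearized curvature of the induced metric, which is $\cK(h)$.

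If $h|_T=0$, the induced metric does not change. The Koszul formula gives $\nabla^{g+h}_UW=S(U,W)+O(h^2)$, whence $R^{g+h}(X,Y)W=E(W)+O(h^2)$. This yields the mixed terms in~\eqref{eq:q}, and the Gauss equation yields the last two terms.
\end{proof}

\section{Background on the two Stiefel manifolds}\label{sec:stiefel}

From now on $n\in\{7,8\}$ and $M=\St(n,2)$, with points $(x_1,x_2)$. We use the inner product $\frac12\operatorname{trace}(\alpha^\top\alpha')$ on $\mathfrak{so}(n)=\Lambda^2\R^n$.

\subsection{Octonionic structure}

The facts in the next paragraph are standard~\cite{HL,Bryant}. Write the octonions as $\R^8=\R\mathbf 1\oplus\R^7$, with cross product $\times$ on $\R^7$. On $\R^7$, consider the alternating forms
\[
\varphi(a,b,c)=\ip{a\times b,c},\qquad \Theta(a,b,c,d)=\ip{a\times b,c\times d}-\ip{a\wedge b,c\wedge d}.
\]
On $\R^8$, let $\Theta$ denote the sum of the latter form and $\mathbf 1^\flat\wedge\varphi$. Let $K=\Gtwo$ if $n=7$ and $K=\Spin(7)$ if $n=8$. Then $K$ preserves $\Theta$ and is transitive on $M$. The stabilizer $G_e\subset K$ of a unit vector $e$ is $\SU(3)$ or $\Gtwo$, respectively. The group $\Gtwo$ is simply transitive on the orthonormal triples $(a,b,w)$ with $w\perp a\times b$. The orthogonal complement of $\mathfrak g_2$ in $\mathfrak{so}(7)$ consists of the maps $u\times\cdot$. The group $\Spin(7)$ is transitive on the orthonormal triples $(a,b,c)$, for which $\Theta(a,b,c,\cdot)$ has norm $1$. The projection of $\mathfrak{so}(8)$ onto the complement of $\mathfrak{spin}(7)$ is $\alpha\mapsto\frac14(\alpha+\alpha\lrcorner\Theta)$.

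\begin{lemma}\label{lem:pairs}
Let $\mathfrak a\supset\mathfrak b$ be one of the pairs $\mathfrak{so}(8)\supset\mathfrak{spin}(7)$, $\mathfrak{so}(7)\supset\mathfrak g_2$, $\mathfrak{spin}(7)\supset\mathfrak g_2$, $\mathfrak g_2\supset\mathfrak{su}(3)$, and let $\mathfrak m=\mathfrak b^\perp$. For commuting $\zeta,\zeta'\in\mathfrak a$, the quantities $|[\zeta_{\mathfrak b},\zeta'_{\mathfrak b}]|$ and $|\zeta_{\mathfrak m}\wedge\zeta'_{\mathfrak m}|$ are bounded by constant multiples of each other.
\end{lemma}

\begin{proof}
We have $[\zeta_{\mathfrak b},\zeta'_{\mathfrak b}]=-[\zeta_{\mathfrak m},\zeta'_{\mathfrak m}]_{\mathfrak b}$. Up to a constant, this is the projection of $\zeta_{\mathfrak m}\wedge\zeta'_{\mathfrak m}\in\mathfrak{so}(\mathfrak m)$ onto the image of $\mathfrak b$. This image is $\mathfrak{so}(7)$, $\mathfrak g_2$, or $\mathfrak{su}(3)$. By compactness, it suffices to show that its complement contains no element $\alpha$ of rank $2$.

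For $\mathfrak g_2$, the nonzero maps $u\times\cdot$ have rank $6$. For $\mathfrak{su}(3)$, with complex structure $I$, the map $\alpha+I\alpha I^{-1}$ would be a multiple of $I$ of rank at most $4$, hence zero. Then $\alpha$ and $I$ would anticommute on the image plane of $\alpha$, where both are rotations, a contradiction.
\end{proof}

Put $m=3$ and $x_3=x_1\times x_2$ if $n=7$, and $m=2$ if $n=8$. The group $L=\SO(m)$ acts freely on $M$ by changing the oriented basis $x_1,\dots,x_m$ of its span. This action commutes with $K$. The quotient $M/L$ is a symmetric space of rank two, namely $\Gtwo/\SO(4)$ or the Grassmannian of oriented planes in $\R^8$.

For $i,j\le m$, let $\rho_{ij}=\ip{dx_i,x_j}$, and let $\eta_i$ be the component of $dx_i$ orthogonal to $x_1,\dots,x_m$. Let $V_{ij}$ be the generator of $L$ with $V_{ij}x_i=x_j$ and $V_{ij}x_j=-x_i$. The $V_{ij}$ span the \emph{vertical} space, and the common kernel of the $\rho_{ij}$ is the \emph{horizontal} space. Unless a metric is specified, norms refer to $\sum_i|\eta_i|^2+\sum_{i<j}\rho_{ij}^2$.

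\subsection{A flat torus and its symmetries}

Fix orthonormal $b_1,b_2,w\in\R^7$ with $w\perp b_3:=b_1\times b_2$, and let $b_i'=w\times b_i$. Let $o=(b_1,b_2)$, and let $T\subset M$ be the torus
\[
x_i=\cos\theta_i\,b_i+\sin\theta_i\,b_i',\qquad \theta_1+\theta_2+\theta_3=0 .
\]
It is an orbit of a maximal torus of $\Gtwo$. Along $T$, with $x_i'=w\times x_i$, we have
\begin{equation}\label{eq:onT}
\rho_{ij}=0,\qquad \eta_i=x_i'\,d\theta_i,\qquad x_i\times x_i'=w .
\end{equation}
Let $\sigma$ be the tangent plane of $T$ at $o$, spanned by $X=\partial/\partial\theta_1$ and $Y=\partial/\partial\theta_2$. Let $\sigma^*$ be the plane spanned by the covectors $\xi_i=\ip{b_i',dx_i}$, $i=1,2$.

Given signs $\eps_1,\eps_2,\eps_w$, put $\eps_3=\eps_1\eps_2$. Let $D\in\Gtwo$ multiply $b_1,b_2,w$ by these signs, and let
\[
F_\eps(x_1,x_2)=(\eps_1Dx_1,\eps_2Dx_2).
\]
These maps fix $o$ and preserve $T$. An object has \emph{character} $\chi$ if every $F_\eps$ multiplies it by $\chi(\eps)$. Thus $X$ and $Y$ have character $\eps_w$, and $V_{ij}$ has character $\eps_i\eps_j$. A tilt toward a vector of character $\chi$ has character $\eps_w\chi$. For $n=7$, the horizontal vectors have characters $\eps_w$, $\eps_w\eps_1$, $\eps_w\eps_2$, $\eps_w\eps_3$.

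The maps with $\eps_w=1$ fix $T$ pointwise, and their common fixed space in $T_oM$ is $\sigma$. Hence, \emph{for every metric invariant under $K$ and the $F_\eps$, the torus $T$ is totally geodesic and flat, and $\sigma^*$ is dual to $\sigma$.} For such a metric, components of $(h,v)$ with different characters are orthogonal for the form $q$.

\subsection{A Riemannian-submersion route to short fibers}

Start from the normal homogeneous metric on $\Gtwo/\SU(2)$ if $n=7$, and on $\SO(8)/\SO(6)$ if $n=8$. The latter is the canonical metric. If $n=8$, first apply the Cheeger deformation by $K$ with a small parameter $t$. This parameter is fixed once and for all; the required smallness, which does not depend on later choices, is determined in section~\ref{sec:eight}. The horizontal space stays orthogonal to $V_{12}$, because the isotropy group $\SU(3)$ fixes $V_{12}$ and no horizontal vector.

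In both cases, now deform by $L$. For all small $c>0$, we obtain a metric
\[
g_c=g^{\mathrm h}+c\sum_{i<j}\rho_{ij}^2 ,
\]
invariant under $K\times L$ and the $F_\eps$, whose horizontal part $g^{\mathrm h}$ is independent of $c$.

Let $Z_0$ and $Z_1$ be the orbits of $\sigma$ under $K\times L$ and $K$, respectively. Let $\cN$ be the orthogonal complement, in the space of tilts, of the tilts tangent to $Z_0$. Every plane near $Z_0$ is a translate under $K\times L$ of $\operatorname{span}(X+X',Y+Y')$ with $v\in\cN$ small. Split $v$ into horizontal and vertical parts and set
\[
\|v\|^2=|v_{\mathrm h}|^2+c^2|v_{\mathrm v}|^2 .
\]

\begin{proposition}\label{prp:gc}
The metric $g_c$ has nonnegative curvature, which vanishes exactly on $Z_0$. Moreover, $H(v)\ge\kappa_0\|v\|^2$ on $\cN$, with $\kappa_0>0$ independent of $c$.
\end{proposition}

\begin{proof}
Identify $T_o^*M$ with the sum $\mathfrak v\oplus\mathfrak p$ of the vertical and horizontal spaces in $\mathfrak g_2$ or $\mathfrak{so}(8)$. The normal metric satisfies $R^*\ge\frac14|[\xi,\xi']|^2$. Hence, by Theorem~\ref{thm:cheeger},
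\begin{equation}\label{eq:lower}
R^*_{g_c}(\xi,\xi')\ge\tfrac14|[\xi,\xi']|^2+
\begin{cases}
c'\,|[\xi_{\mathfrak v},\xi'_{\mathfrak v}]|^2&\text{if }n=7,\\
\frac14t^3\,|[\xi_{\mathfrak k},\xi'_{\mathfrak k}]|^2&\text{if }n=8,
\end{cases}
\end{equation}
with $c'>0$. A nonzero $V\in\mathfrak v$ has disjoint spectra on $\operatorname{span}(b_1,\dots,b_m)$ and on its complement. Up to scale, they are $\{0,\pm\mathrm i\}$ and $\{\pm\mathrm i/2\}$ for $n=7$, and $\{\pm\mathrm i\}$ and $\{0\}$ for $n=8$. Elements of $\mathfrak p$ exchange these two subspaces, so $\operatorname{ad}_V$ is injective on $\mathfrak p$.

Suppose that the right-hand side of~\eqref{eq:lower} vanishes on a plane. Then $\xi_{\mathfrak v}$ and $\xi'_{\mathfrak v}$ are dependent, so we may assume $\xi\in\mathfrak p$. The $\mathfrak p$-component of $[\xi,\xi']=0$ gives $\xi'\in\mathfrak p$. The plane is thus a maximal abelian subspace of $\mathfrak p$, and all such subspaces are conjugate under the isotropy group of $M/L$~\cite[Chapter~V]{Helgason}. For $n=7$, this gives $Z_0$.

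For $n=8$, up to the action of $L$, the plane is spanned by $x_1\wedge z_1$ and $x_2\wedge z_2$ with $x_1,x_2,z_1,z_2$ orthonormal. By Lemma~\ref{lem:pairs}, the last term of~\eqref{eq:lower} is then comparable to $1-\Theta(x_1,z_1,x_2,z_2)^2$. This is the squared sine of the angle between $z_2$ and a unit vector determined by $x_1,z_1,x_2$. It vanishes exactly on $Z_0$, and it does so nondegenerately.

Next, linearize $[\xi,\xi']$ at $\sigma^*$. By the restricted root decomposition, its kernel on horizontal tilts is the tangent space to the set of maximal abelian subspaces. Vertical tilts are mapped to $\mathfrak p$, which is orthogonal to the image of the horizontal tilts. They are mapped injectively, because each $\operatorname{ad}_{V_{ij}}$ is injective and the $V_{ij}$ have distinct characters. Finally, passing from vectors to covectors multiplies vertical components by $c$ and acts on horizontal components independently of $c$. The bound on $H$ follows.
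\end{proof}

\section{Preparatory lemmas}\label{sec:lemmas}

Let $\Pi_i=\operatorname{span}(b_i,b_i')$ for $i=1,2,3$, except that $\Pi_3=(\Pi_1\oplus\Pi_2)^\perp$ when $n=8$. For a unit vector $e\in\R^n$, let $a_i$ be its projection onto $\Pi_i$, and put
\[
A(e)=|a_1||a_2|+|a_1||a_3|+|a_2||a_3| .
\]
Thus $A(e)=0$ if and only if $e$ lies in some $\R w\oplus\Pi_l$ (for $n=7$) or in some $\Pi_l$ (for $n=8$).

\begin{lemma}\label{lem:moment}
There is a constant $C_0$ with the following property. If the $G_e$-moments of a plane $P\subset T_o^*M$ commute, then $A(e)\le C_0\operatorname{dist}(P,\sigma^*)$.
\end{lemma}

\begin{proof}
The $K$-moments $\zeta_1,\zeta_2$ of $\xi_1,\xi_2$ are the projections of $b_1\wedge b_1'$ and $b_2\wedge b_2'$ onto $\mathfrak k$. They commute and act on each $\Pi_i$ as multiples of one orthogonal complex structure. The multiples are $\frac13(2,-1,-1)$ and $\frac13(-1,2,-1)$ for $n=7$, where both maps annihilate $w$. They are $\frac14(3,-1,-1)$ and $\frac14(-1,3,-1)$ for $n=8$.

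All the $2\times2$ minors of these weights are nonzero, so $|\zeta_1e\wedge\zeta_2e|$ is comparable to $A(e)$. The map $\zeta\mapsto\zeta e$ identifies the complement of $\mathfrak g_e$ in $\mathfrak k$ with $e^\perp$. By Lemma~\ref{lem:pairs}, the norm of the bracket of the $G_e$-moments at $\sigma^*$ is therefore comparable to $A(e)$. This norm is a Lipschitz function of the plane, uniformly in $e$.
\end{proof}

Let $f_i=\ip{e,x_i}$. The main perturbation is built from the $G_e$-invariant tensors
\[
B_{ij}=4f_if_j\,\Theta(x_i,\eta_i,x_j,\eta_j)
+2\rho_{ij}\bigl[f_i\,\Theta(x_i,e,x_j,\eta_j)-f_j\,\Theta(x_i,\eta_i,x_j,e)\bigr].
\]
We set
\[
B^e=\begin{cases}B_{23}+B_{31}&\text{if }n=7,\\ B_{12}&\text{if }n=8,\end{cases}
\qquad\qquad h_y=2\sum_{i<j}y_{ij}\ip{\eta_i,\eta_j},
\]
where the $y_{ij}$ are real parameters. Note that $h_y|_T=0$.

Along $T$, put $f_i'=\ip{e,x_i'}$, so that $df_i=f_i'd\theta_i$, $df_i'=-f_id\theta_i$, and $f_i^2+f_i'^2=|a_i|^2$. By~\eqref{eq:onT}, the three $\Theta$-terms in $B_{ij}$ restrict to $d\theta_id\theta_j$, $f_i'd\theta_j$, and $f_j'd\theta_i$, respectively. Hence
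\begin{equation}\label{eq:KB}
B_{ij}|_T=4f_if_j\,d\theta_id\theta_j,\qquad \cK(B_{ij})=2f_i'f_j',\qquad |\cK(B^e)|\le2A(e).
\end{equation}

\begin{lemma}\label{lem:B}
Assume $A(e)=0$. Then $B_{ij}|_T=0$, and $\cK(\cL_VB_{ij})=0$ for every generator $V$ of $L$. For $h=B_{ij}$, the right-hand side of~\eqref{eq:S} equals
\[
(|a_i|^2-|a_j|^2)\,d\theta_id\theta_j
\]
if $N=V_{ij}$, and vanishes for the other generators $V_{kl}$.
\end{lemma}

\begin{proof}
All products $f_kf_l$ with $k\ne l$ vanish on $T$. The Lie derivatives of the forms $\rho_{kl}$ along the generators are combinations of these forms, so they vanish on $T$ too. Therefore
\[
(\cL_{V_{ij}}B_{ij})|_T=4(f_j^2-f_i^2)\,d\theta_id\theta_j ,
\]
while the other generators give $0$. The operator $\cK$ annihilates this tensor, because $f_i$ depends only on $\theta_i$.

Moreover, $B_{ij}(\cdot,V_{ij})$ restricts to $f_if_i'd\theta_j-f_jf_j'd\theta_i$, and $B_{ij}(\cdot,V_{kl})$ restricts to $0$ for the other generators. The right-hand side of~\eqref{eq:S} with $N=V_{ij}$ is thus
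\[
\bigl(f_i'^2-f_i^2-f_j'^2+f_j^2+2f_i^2-2f_j^2\bigr)\,d\theta_id\theta_j ,
\]
as claimed.
\end{proof}

The next lemma adapts the short-fiber mechanism of~\cite{GFL1}.

\begin{lemma}\label{lem:short}
There are $\kappa,C>0$, independent of $c$, such that the form $q$ of $g_c$ satisfies
\[
q(h_y+sB^e,v)\ge\kappa\|v\|^2+\Bigl(\frac\kappa c-C\Bigr)(|y|^2+s^2)
\]
for all $y$, $s$, $v\in\cN$, and all unit vectors $e\in\Pi_l$ with $l\le m$.
\end{lemma}

\begin{proof}
By~\eqref{eq:S}, we have $S=S^{\mathrm h}+c^{-1}\sum_{i<j}P_{ij}V_{ij}$, where $S^{\mathrm h}$ is horizontal and independent of $c$. Since $\cL_{V_{ij}}\ip{\eta_i,\eta_j}=|\eta_j|^2-|\eta_i|^2$, Lemma~\ref{lem:B} gives
\[
P_{ij}=y_{ij}(d\theta_i^2-d\theta_j^2)+s\,p_{ij}\,d\theta_id\theta_j .
\]
The $p_{ij}$ are constants in $\{0,\pm1\}$, and at least one is nonzero. Each $d\theta_i\wedge d\theta_j$ equals $\pm d\theta_1\wedge d\theta_2$. The last two terms of~\eqref{eq:q} therefore add up to
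\[
c^{-1}\sum_{i<j}\bigl(y_{ij}^2+\tfrac14s^2p_{ij}^2\bigr)+O(|y|^2+s^2).
\]

For horizontal fields $U,N$, the derivative $\nabla_UN$ is independent of $c$. Also, $\nabla_UV_{ij}$ is $c$ times a horizontal vector independent of $c$. As the $P_{ij}$ have constant coefficients, $|E(X)|+|E(Y)|\le C(|y|+|s|)$ uniformly in $c$. The mixed terms of~\eqref{eq:q} are thus at most $C(|y|+|s|)\|v\|$ in absolute value. Proposition~\ref{prp:gc} and the inequality of arithmetic and geometric means conclude the proof.
\end{proof}

\section{A homogeneous metric with few flat planes}\label{sec:few}

Consider the $K$-invariant metric
\[
g_{c,\delta}=g_c+\delta h_0,\qquad h_0=|\eta_1|^2-|\eta_2|^2=\sum_i\alpha_i|\eta_i|^2,\qquad (\alpha_1,\alpha_2,\alpha_3)=(1,-1,0).
\]

\begin{proposition}\label{prp:few}
If $c$ is small and then $\delta>0$ is small, the metric $g_{c,\delta}$ has nonnegative curvature, which vanishes exactly on $Z_1$. Its form $q(h_y,v)$ is positive definite in $(y,v)$, $v\in\cN$.
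\end{proposition}

\begin{proof}
Outside a fixed neighborhood of $Z_0$, positivity follows from Proposition~\ref{prp:gc} for small $\delta$. A plane in the neighborhood is a translate of a tilted plane at $o$ by an element of $K$ and an element $\Omega\in L$. The pullback of $g_{c,\delta}$ by this translation is
\[
g_c+\sum_i\nu_i|\eta_i|^2+h_y ,
\]
where $\nu$ and $y$ are the diagonal and off-diagonal entries of the conjugate of $\delta\operatorname{diag}(\alpha_i)$ by $\Omega$.

The torus $T$ is totally geodesic and flat for $g_c+\sum\nu_i|\eta_i|^2$, so Lemma~\ref{lem:taylor} applies to this metric. Its form $q(h_y,v)$ is positive definite at $\nu=0$ by Lemma~\ref{lem:short}, hence also for small $\nu$. The curvature is thus bounded below by a positive multiple of $|y|^2+|v|^2$. Since the $\alpha_i$ are distinct, $y=0$ only if $\Omega$ is a signed permutation matrix. Such matrices preserve $Z_1$.
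\end{proof}

\section{Metrics of positive curvature}\label{sec:positive}

\begin{theorem}\label{thm:main}
The manifold $\St(7,2)$ admits an $\SU(3)$-invariant metric of positive sectional curvature. The manifold $\St(8,2)$ admits a $\Gtwo$-invariant metric of positive sectional curvature.
\end{theorem}

The rest of this section proves the theorem. We use $g_{c,\delta}+sh^e$, where $h^e$ is the $G_e$-invariant tensor
\begin{align}
h^e&=B^e+\Lambda k^e,& k^e&=2\rho_{12}\ip{e,x_2\times\eta_2}&&\text{if }n=7,\label{eq:h7}\\
h^e&=B^e+\tau l^e,& l^e&=f_1\bigl[\Theta(x_1,\eta_1,x_2,\eta_2)+\lambda\bigl((1-f_1^2)|\eta_2|^2-\Theta(x_1,e,x_2,\eta_2)^2\bigr)\bigr]&&\text{if }n=8.\label{eq:h8}
\end{align}
The constants are chosen in the order $c$, $\delta$, then $\Lambda$ or $(\lambda,\tau)$, and finally $s$. By Corollary~\ref{cor:lift}, it suffices to show that $g_{c,\delta}+sh^e$ has positive curvature on its $G_e$-abelian planes for small $s>0$.

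\subsection{Reduction to a quadratic inequality}

We have $k^e|_T=0$ and
\[
l^e|_T=f_1\,d\theta_1d\theta_2+\lambda f_1(1-|a_1|^2)\,d\theta_2^2 .
\]
Hence
\begin{equation}\label{eq:Kl}
\cK(k^e)=0,\qquad \cK(l^e)=\tfrac12\lambda f_1(1-|a_1|^2),\qquad |\cK(l^e)|\le|\lambda|A(e).
\end{equation}

Suppose that, along a sequence $s\to0^+$, there are $G_e$-abelian planes of nonpositive curvature. By Proposition~\ref{prp:few}, they approach $Z_1$. We move each of them to a tilted plane at $o$, using an element of $K$ and an element $\Omega=\exp\sum\psi_{ij}V_{ij}$ of $L$, with $\psi\to0$ and $v\to0$. The vector $e$ now varies along the sequence, and the metric becomes
\[
g_{c,\delta}+\delta(\Omega^*h_0-h_0)+s\,\Omega^*h^e .
\]
To first order, $\delta(\Omega^*h_0-h_0)=h_y$ with $y_{ij}=\delta(\alpha_i-\alpha_j)\psi_{ij}$. This is an invertible linear change of variables. The tensor $\Omega^*h_0-h_0$ has constant coefficients on $T$, so $\cK$ annihilates it. From now on, $q$ refers to $g_{c,\delta}$. Lemma~\ref{lem:taylor} gives
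\begin{equation}\label{eq:master}
0\ge s\cK(h^e)+q(h_y+sh^e,v)+s\sum_{i<j}\psi_{ij}\cK(\cL_{V_{ij}}h^e)+O(3).
\end{equation}

To first order, the covector dual to $X+X'$ differs from $g_{c,\delta}(X,\cdot)$ by
\[
g_{c,\delta}(X',\cdot)+(h_y+sh^e)(X,\cdot),
\]
and likewise for $Y$. For $n=7$, the contribution of $s\Lambda k^e$ is $0$ for $X$, and it is $r\rho_{12}$ for $Y$, where
\[
r=s\Lambda\ip{e,w}.
\]
Accordingly, write
\[
v=\tilde v+rv_*,\qquad v_*=(0,-V_{12}/c).
\]
For $n=8$, put $r=0$ and $\tilde v=v$, and assume $|\lambda|,\tau\le1$. Lemma~\ref{lem:moment}, together with~\eqref{eq:KB} and~\eqref{eq:Kl}, yields
\begin{equation}\label{eq:penalty}
A(e)+|\cK(h^e)|\le C_1(\|\tilde v\|+|y|+|s|)+O(2),
\end{equation}
where \emph{$C_1$ is independent of $c$, $\delta$, $\Lambda$, $\lambda$, and $\tau$.}

Since $q(h_y,v)$ is positive definite, \eqref{eq:master} and~\eqref{eq:penalty} imply that $y$, $v$, and $A(e)$ are $O(s)$. Along a subsequence, $e$ converges to a vector with $A(e)=0$, and $(\psi,y,v)/s$ converges. Denote the limits by the same letters. Dividing~\eqref{eq:master} by $s^2$, we obtain
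\begin{equation}\label{eq:limit}
q(h_y+h^e,v)+\sum_{i<j}\psi_{ij}\cK(\cL_{V_{ij}}h^e)\le C_1(\|\tilde v\|+|y|+1).
\end{equation}

We now fix $c$ so small that Lemma~\ref{lem:short} makes $q(h_y+sB^e,v)-C_1|s|(\|v\|+|y|+|s|)$ positive away from the origin when $\delta=0$. By continuity and homogeneity, there is $\kappa_1>0$ such that, for all small $\delta$ and all unit $e\in\Pi_l$ with $l\le m$,
\begin{equation}\label{eq:margin}
q(h_y+sB^e,v)-C_1|s|(\|v\|+|y|+|s|)\ge\kappa_1(|v|^2+|y|^2+s^2).
\end{equation}
It remains to handle the other vectors $e$ with $A(e)=0$. This is the role of $k^e$ and $l^e$.

\subsection{Case $n=7$}

Let $V=V_{12}$, and define $JU$, for $U$ tangent to $T$, by $g_{c,\delta}(JU,\cdot)=\frac12d\rho_{12}(U,\cdot)$. The vector $JU$ has character $\eps_w\eps_3$, so it is orthogonal to $T$ and to $V$. The form $\ip{e,x_2\times\eta_2}$ restricts to the parallel form $\ip{e,w}d\theta_2$ on $T$, and $\rho_{12}$ restricts to $0$. For $h=k^e$, formula~\eqref{eq:S} therefore gives
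\[
S(U,U)=2\ip{e,w}\,d\theta_2(U)\,JU .
\]
Hence $k^e$ may be replaced by $\ip{e,w}k^w$ in~\eqref{eq:q}.

\begin{lemma}\label{lem:k}
As $\delta\to0$, we have $q(k^w,v_*)=2\delta/c^2+O(\delta^2)$. For $e\in\Pi_1\cup\Pi_2\cup\Pi_3$, the $q$-product of $(k^w,v_*)$ with $(h_y+sB^e,\tilde v)$ is $O(\delta|\tilde v|)$.
\end{lemma}

\begin{proof}
For $h=k^w$, we have $S(X,X)=0$, $S(X,Y)=JX$, and $S(Y,Y)=2JY$. Writing $g=g_{c,\delta}$ and using $g(S,V)=0$, we find
\[
g(E(X),V)=-g(JX,\nabla_XV),\qquad g(E(Y),V)=g(JX,\nabla_YV)-2g(JY,\nabla_XV).
\]
Consider the tilt $v=(aV,bV)$, and put $U=bX-aY$. Then $H(v)=R_g(U,V)$. Differentiating twice the squared speed of the geodesic tangent to $U$ along the flow of $V$ gives
\[
R_g(U,V)=|\nabla_UV|^2-\tfrac12(\cL_V^2g)(U,U).
\]
The acceleration term $U\,g(\nabla_VV,U)$ is absent, because a torus of isometries commuting with $V$ is transitive on $T$.

If $\delta=0$, then $V$ is a Killing field and $\nabla_UV=cJU$. In this case~\eqref{eq:q} becomes
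\begin{equation}\label{eq:square}
q\bigl(k^w,(aV,bV)\bigr)=\bigl|J\bigl((1+cb)X-caY\bigr)\bigr|^2 .
\end{equation}
For general $\delta$, we have $\cL_V^2g=-4\delta(|\eta_1|^2-|\eta_2|^2)$. Thus
\[
q(k^w,v_*)=\Bigl|JX-\frac1c\nabla_XV\Bigr|^2+\frac{2\delta}{c^2},
\]
and the first term is $O(\delta^2)$.

The pair $(k^w,v_*)$ has character $\eps_w\eps_1\eps_2$. Among the $h_y$ and the tilts, only the tilts $(aV,bV)$ have this character. By~\eqref{eq:square}, their product with $(k^w,v_*)$ vanishes at $\delta=0$, so it is $O(\delta)$.

Finally, restrict to the maps $F_\eps$ with $\eps_w=1$. The corresponding $D$ send $e\in\Pi_l$ to $\pm e$, and $B_{ij}$ is even in $e$. So $B_{23}$ and $B_{31}$ have characters $\eps_1$ and $\eps_2$, whereas $(k^w,v_*)$ has character $\eps_1\eps_2$. These products vanish as well.
\end{proof}

For unit $e$ with $A(e)=0$, define
\[
\mathcal F^e(y,\tilde v,r,s)=q(h_y+sB^e+rk^w,\ \tilde v+rv_*)-C_1|s|(\|\tilde v\|+|y|+|s|).
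\]
If $\ip{e,w}=0$, then~\eqref{eq:margin} and Lemma~\ref{lem:k} give, for small $\delta$,
\[
\mathcal F^e\ge\kappa_1(|\tilde v|^2+|y|^2+s^2)-C\delta|r||\tilde v|+\frac{\delta}{c^2}r^2 .
\]
Fix $\delta>0$ so small that the right-hand side is positive definite.

The function $\mathcal F^e$ is continuous in all its arguments and homogeneous of degree two in $(y,\tilde v,r,s)$. It is independent of $e$ when $s=0$. It is thus positive on the unit sphere whenever $\ip{e,w}=0$ or $s=0$. By compactness, there is $\gamma>0$ such that it is positive away from the origin whenever $|\ip{e,w}|\le\gamma$ or $|s|\le\gamma|r|$.

Take $\Lambda=\gamma^{-2}$. Then $\mathcal F^e(y,\tilde v,\Lambda\ip{e,w},1)>0$ for every $e$ with $A(e)=0$. The sum in~\eqref{eq:limit} vanishes, by Lemma~\ref{lem:B} and because $\cL_{V_{ij}}k^e$ restricts to $0$ on $T$. Hence~\eqref{eq:limit} is contradicted, which proves the theorem for $n=7$.

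\subsection{Case $n=8$}\label{sec:eight}

Suppose first that the limit $e$ lies in $\Pi_1$ or $\Pi_2$. For $\tau=0$, inequality~\eqref{eq:limit} contradicts~\eqref{eq:margin} and Lemma~\ref{lem:B}. By the quadratic margin in~\eqref{eq:margin}, the contradiction persists for small $\tau>0$, uniformly in $|\lambda|\le1$.

Suppose now that the limit lies in $\Pi_3$. We exclude this case for every $\tau>0$, after choosing $t$ and $\lambda$. The subgroup $\SU(2)\subset K$ that fixes $T$ pointwise is transitive on the unit sphere of $\Pi_3$. Since $A(e)=O(s)$, we may therefore assume that along the sequence
\[
e=\mathbf 1+s\dot e+o(s),\qquad \dot e\in\Pi_1\oplus\Pi_2 .
\]
Put $z=\ip{\dot e,b_1}$. By~\eqref{eq:KB} and~\eqref{eq:Kl}, $\cK(h^e)/s\to\frac12\tau\lambda z$.

For $e=\mathbf 1$, the functions $f_1$ and $f_2$ vanish along $T$. So do the full tensors $B^e$ and $l^e$. The Lie derivatives $\cL_{V_{12}}B^e$ and $\cL_{V_{12}}l^e$ restrict to $0$ on $T$, and $S=0$ for $h=B^e$. The limit of~\eqref{eq:master} is thus
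\begin{equation}\label{eq:limit8}
\tfrac12\tau\lambda z+q(h_y+\tau l^{\mathbf 1},v)\le0 .
\end{equation}
The tensor $l^{\mathbf 1}$ has character $\eps_1$, and $h_y$ has character $\eps_1\eps_2$. Let $v_1$ be the component of $v$ with character $\eps_1$. Then
\[
q(h_y+\tau l^{\mathbf 1},v)=q(\tau l^{\mathbf 1},v_1)+q(h_y,v-v_1)\ge q(\tau l^{\mathbf 1},v_1).
\]

\medskip\noindent\underline{Step 1}: the second fundamental form. For $h=l^{\mathbf 1}$, formula~\eqref{eq:S} gives $S=-\frac12(d\theta_1d\theta_2+\lambda\,d\theta_2^2)\nabla f_1$. Hence
\[
q(\tau l^{\mathbf 1},v_1)=H(v_1)+\tau\ell(v_1)+\tfrac1{16}\tau^2|\nabla f_1|^2 .
\]
The linear form $\ell=\ell^0+\lambda\ell^1$ is built from the values $\operatorname{Hess}f_1(U,N)$, with $U\in\sigma$ and $N$ of character $\eps_w\eps_1$. Such vectors $N$ are spanned by the velocities $(w,0)$ and $(0,b_3')$. They are horizontal and tangent to $\St(7,2)$.

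These values of the Hessian do not depend on $c$, by the Koszul formula and because $V_{12}f_1=f_2=0$ on $T$. They vanish when $t=0$, since the reflection in $\mathbf 1^\perp$ is then an isometry that fixes $\St(7,2)$ and reverses $f_1$. Thus $\ell^0$ and $\ell^1$ are $O(t)$, uniformly in $c$ and in small $\delta$. Moreover, $|\nabla f_1|^2\ge\frac12$ for small $\delta$, because Cheeger deformations do not decrease the norms of covectors.

\medskip\noindent\underline{Step 2}: the tilts of character $\eps_1$. In terms of covectors, these tilts add multiples of $\ip{w,dx_1}$ and $\ip{b_3',dx_2}$ to $\xi_1$ and $\xi_2$. One combination is tangent to the $\Gtwo$-orbit of $\sigma^*$. By $\Gtwo$-invariance, it affects neither $H$, nor $\ell$, nor the linearized bracket of the moments. Modulo this combination, $v_1$ corresponds to the covectors
\[
\xi_1+u_1\ip{b_3',dx_2},\qquad \xi_2+u_2\ip{w,dx_1}+\Delta\ip{b_3',dx_2}.
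\]
The linearization of $[\xi,\xi']$ has norm $|u|$, where $u=(u_1,u_2)$. By~\eqref{eq:lower}, $H(v_1)\ge\frac15|u|^2$ for small $t$ and $\delta=0$. As $H$ is positive definite on $\cN$, we still have $H(v_1)\ge\frac18|u|^2$ for small $\delta$.

\medskip\noindent\underline{Step 3}: the constraint. The planes of the sequence are $G_e$-abelian. Linearize this condition and take the component with character $\eps_1$. We obtain a linear relation between $z$, $u$, and $\Delta$. Its coefficients do not depend on the metric, since the moments of covectors do not.

The coefficient of $\Delta$ is nonzero. Indeed, $b_1\wedge b_1'$ and $b_2\wedge(b_2'+\Delta b_3')$ are commuting elements of $\mathfrak{so}(7)$. Their components orthogonal to $\mathfrak g_2$ are proportional to $w$ and $w+\Delta\,b_2\times b_3'=w-\Delta b_1'$. By Lemma~\ref{lem:pairs}, the bracket of their $\mathfrak g_2$-components has exact order $\Delta$. Hence
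\[
\Delta=j_0z+j_1u_1+j_2u_2
\]
with absolute constants $j_0,j_1,j_2$.

\medskip\noindent\underline{Step 4}: the choice of $\lambda$ and $t$. Let $\ell^0_\Delta$ and $\ell^1_\Delta$ be the coefficients of $\Delta$ in $\ell^0$ and $\ell^1$. For small $t$, the equation
\[
\tfrac12\lambda+j_0(\ell^0_\Delta+\lambda\ell^1_\Delta)=0
\]
has a solution $\lambda=O(t)$, in particular with $|\lambda|\le1$. With this choice, $z$ cancels from $\frac12\lambda z+\ell(v_1)$, which is then at most $C_2t|u|$ in absolute value. The constant $C_2$ is independent of $t$, $c$, and $\delta$. The left-hand side of~\eqref{eq:limit8} is therefore at least
\[
\tfrac18|u|^2-C_2t\tau|u|+\tfrac1{32}\tau^2 .
\]
This is positive if $C_2t<\frac18$, which contradicts~\eqref{eq:limit8}. All the conditions on $t$ are independent of the later choices, as announced in section~\ref{sec:stiefel}. The proof of Theorem~\ref{thm:main} is complete. \qed

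\section{Concluding remarks}

The action of $\SU(3)$ on $\St(7,2)$ has cohomogeneity three, and that of $\Gtwo$ on $\St(8,2)$ has cohomogeneity two. The latter value is the smallest possible, since the classifications in~\cite{BB,GWZ} exclude $S^6\times S^7$ in cohomogeneity zero and one.

The construction is perturbative, and we have not estimated the pinching constants or the injectivity radii of the new metrics. In particular, it has no bearing on the conjecture of~\cite{AM}, which concerns homogeneous metrics.

We have not settled the existence question for all Stiefel manifolds. The proof depends on a $4$-form $\Theta$ that equals $\pm1$ on every flat torus of a suitable homogeneous metric, and we have such a form only for $n=4,7,8$. The cases $\St(5,2)$ and $\St(6,2)$, the cases $\St(n,2)$ with $n\ge9$, and the general case $p\ge3$ are left open.

\end{document}
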